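\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\supp}{supp}

\title[The Second Vanishing Theorem and $q$-completeness]{The Second Vanishing Theorem and the $q$-completeness of complements of projective curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a curve in complex projective $n$-space is $(n-1)$-complete, in the sense of Andreotti and Grauert, if and only if the curve is connected. The curve may be singular and reducible. In particular, the complement of every connected curve in $\PP^3$ is $2$-complete, as it would be if the curve were a set-theoretic complete intersection. We also show that a connected space curve containing a complete intersection curve lies on a surface in which its complement is affine. Some open questions are collected at the end.
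\end{abstract}

\maketitle

\section{Introduction}

The cohomology of the complement of a subvariety of $\PP^n=\PP^n(\mathbb C)$ can be studied algebraically or analytically. On the algebraic side, Hartshorne \cite[Theorem 7.5]{Har68} proved that a closed subset $A\subset\PP^n$ is connected and of positive dimension exactly when $H^i(\PP^n\setminus A,\mathcal F)=0$ for all $i\geq n-1$ and all coherent algebraic sheaves $\mathcal F$. This is the Second Vanishing Theorem. Its local form is now known for every regular local ring: see \cite{Ogu73,PS73,HL90} in equal characteristic, \cite{Zha21} in unramified mixed characteristic, and \cite{Sch26} in the ramified case.

On the analytic side, vanishing theorems come from the following notion.

\begin{definition}
A smooth real function on a complex manifold is \emph{$k$-positive} if its Levi form has at least $k$ positive eigenvalues at every point. A complex manifold of dimension $n$ is \emph{$q$-complete} if it has an $(n-q+1)$-positive exhaustion function.
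\end{definition}

Andreotti and Grauert \cite{AG62} proved that coherent analytic sheaves on a $q$-complete manifold have no cohomology in degrees $\geq q$. If a curve in $\PP^n$ is cut out set-theoretically by $n-1$ equations, then its complement is $(n-1)$-complete. Whether every connected curve is cut out in this way is a classical question, already for $n=3$. The next problem lies between that question and the Second Vanishing Theorem; see \cite{Col97a,Col97b} for its background.

\begin{problem}\label{prob}
Let $A\subset\PP^n$ be a connected curve. Is $\PP^n\setminus A$ an $(n-1)$-complete manifold? In particular, is the complement of a connected curve in $\PP^3$ always $2$-complete?
\end{problem}

Several weaker statements are known. The complement is $n$-complete, as is every connected noncompact $n$-fold \cite{GW75}. For smooth $A$, Barth \cite{Bar70} found an exhaustion that is $2$-positive outside a compact set. M.~Peternell \cite{Pet86} showed that the complement is $(n-1)$-complete with corners. These two results also hold for disconnected curves, and for $n\geq3$ the smoothing of corners by Diederich and Forn\ae ss \cite{DF85} returns only $n$-completeness. The closest earlier result is Col\c toiu's proof \cite{Col97a} of a conjecture of Barth: if $A$ is connected, then $H^{n-1}(\PP^n\setminus A,\mathcal F)=0$ for all coherent analytic sheaves $\mathcal F$. To our knowledge, Problem \ref{prob} has remained open even for smooth curves in $\PP^3$. We solve it as follows.

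\begin{theorem}\label{main}
Let $A\subset\PP^n$ be a curve, with $n\geq2$. Then $\PP^n\setminus A$ is $(n-1)$-complete if and only if $A$ is connected.
\end{theorem}

One ingredient of the proof is purely algebraic.

\begin{theorem}\label{affine}
Let $B\subset\PP^3$ be a connected curve. Suppose that $B$ contains a curve cut out set-theoretically by two forms. Then $B$ lies on an irreducible surface $\Sigma$ such that $\Sigma\setminus B$ is smooth and affine.
\end{theorem}

The existence of such a surface is one of the necessary conditions for a curve to be a set-theoretic complete intersection studied by Hartshorne and Polini \cite{HP21}.

Our plan loosely parallels Zhang's treatment of the Second Vanishing Theorem \cite{Zha21}. There one first proves a finiteness statement, and then uses connectedness, through a theorem of Peskine and Szpiro, to turn finiteness into vanishing. A spanning tree of the components, as in \cite{HL90}, reduces the problem to an irreducible curve. For us, the counterpart of finiteness is a $2$-positive function near one irreducible component of $A$. We make the region where it is $2$-positive large enough to contain a complete intersection curve $Z$. Connectedness then spreads positivity from $Z$ to all of $A\cup Z$, one component at a time, and gives a global function with poles on $A\cup Z$. Finally, the first function is used to remove the pole along $Z$.

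The tools are collected in \S\ref{sec:glue}. In \S\ref{sec:red} we reduce Theorem \ref{main} to $n=3$. Theorem \ref{affine} is proved in \S\ref{sec:affine} and Theorem \ref{main} in \S\ref{sec:main}. Remarks and open questions are in \S\ref{sec:q}.

A curve is a reduced projective algebraic set of pure dimension one. We write $\LL f$ for the Levi form of $f$, and $\omega=\LL\log|z|^2$ for the Fubini--Study form. Plurisubharmonic is abbreviated to psh. A function on an analytic set is \emph{strictly psh} if it is locally the restriction of a smooth strictly psh function on the ambient space.

\section{Ridges and gluing}\label{sec:glue}

We need the following results from the literature.

\begin{theorem}\label{known}
\
\begin{enumerate}
\item \cite[Theorem 4]{Dem90} Let $\psi$ be strictly psh on a closed analytic subset $Y$ of a complex manifold, and let $\delta>0$. Then there is a strictly psh function on a neighborhood of $Y$ that differs from $\psi$ by less than $\delta$ on $Y$.
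\item \cite{Nar61,Nar62} A reduced complex space is Stein if and only if its normalization is Stein. A Stein space has a strictly psh exhaustion.
\item \cite{Sim63} In a normal Stein surface, the complement of a closed analytic subset of pure dimension one is Stein.
\end{enumerate}
\end{theorem}

\begin{remark}\label{convex}
Let $u$ be $k$-positive near a set $E$, with $u|_E$ proper and $\inf_E u>t_0$. Let $\gamma$ be a continuous Hermitian form along $E$. Then there is a smooth convex function $\theta$, zero on $(-\infty,t_0]$ and with $\theta'>0$ on $(t_0,\infty)$, such that $\LL\theta(u)+\gamma$ has at least $k$ positive eigenvalues at each point of $E$. Indeed, $\LL\theta(u)\geq\theta'(u)\LL u$, and the $k$-th largest eigenvalue of $\LL u$ has a positive lower bound on each sublevel set of $u|_E$.
\end{remark}

Fix a smooth convex function $\mu$ with $\mu(t)=\max(t,0)$ for $|t|\geq1/8$, and set
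\[M(x,y)=x-\mu(x-y).\]
Then $\min(x,y)-1/8\leq M(x,y)\leq\min(x,y)$, and $M(x,y)=\min(x,y)$ when $|x-y|\geq1/8$. We allow one argument to be $+\infty$. Since
\[\LL M(f,g)=(1-\mu')\LL f+\mu'\LL g-\mu''\,|\partial(f-g)|^2,\]
the function $M(f,g)$ is $(k-1)$-positive when $f$ is $k$-positive and $g$ is strictly psh. Likewise, the regularized maximum $g+\mu(f-g)$ of two strictly psh functions is strictly psh. The next lemma is a form of a standard construction in $q$-convexity.

\begin{lemma}\label{min}
Let $\Omega\subseteq\PP^n$ be open, let $\Sigma\subset\Omega$ be closed and analytic, and let $C\subset\Sigma$ be a curve. Let $\phi$ be $k$-positive on $\Omega\setminus\Sigma$, tending to $+\infty$ along $\Sigma$. Let $\psi$ be strictly psh near $\Sigma\setminus C$, with $\psi|_{\Sigma\setminus C}$ tending to $+\infty$ along $C$. Let $\Omega'\Subset\Omega$ be an open neighborhood of $C$, put $X=\overline{\Omega'}\setminus C$, and let $C'\subset\PP^n$ be a closed set with $C'\cap\Sigma\subset C$.

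Then there are a closed neighborhood $V$ of $\Sigma\cap X$ in $X$ and a smooth convex increasing function $\chi$ with the following properties. The set $V$ misses $C'$, the function $\psi$ is defined and proper on $V$, and $\chi(t)=t$ for $t\leq2$. For all large $c$, the function
\[u=M(\phi-c,\chi(\psi))\ \text{ on }V,\qquad u=\phi-c\ \text{ on }X\setminus V\]
is continuous on $X$, is smooth and $(k-1)$-positive on $\Omega'\setminus C$, and tends to $+\infty$ along $C$.
\end{lemma}

\begin{proof}
On $\Sigma\cap X$ the function $\psi$ is proper and bounded below. For each integer $j$, choose a compact neighborhood in $X$ of $\Sigma\cap X\cap\{j\leq\psi\leq j+1\}$ that misses $C'$ and on which $j-1<\psi<j+2$. Take these neighborhoods so small that they form a locally finite family in $X$, and let $V$ be their union.

The boundary $\partial V$ of $V$ in $X$ misses $\Sigma$. Hence $\phi$ is bounded on each compact set $\partial V\cap\{\psi\leq t\}$. Choose $\chi$ so that $\chi(\psi)>\phi+1$ on $\partial V\cap\{\psi\geq3\}$. For large $c$ we then have $\chi(\psi)>\phi-c+1$ on all of $\partial V$, so the two formulas for $u$ agree near $\partial V$. Near $\Sigma\cap X$ we have $u=\chi(\psi)$. The positivity of $u$ follows from the formula for $\LL M$. Finally, both $\phi$ and $\psi|_V$ tend to $+\infty$ along $C$.
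\end{proof}

\begin{corollary}\label{strata}
Let $C\subset\Sigma\subset\PP^n$, where $C$ is a curve and $\Sigma$ is closed and analytic. If $\Sigma\setminus C$ is Stein and $\PP^n\setminus\Sigma$ has a $k$-positive exhaustion, then $\PP^n\setminus C$ has a $(k-1)$-positive exhaustion.
\end{corollary}

\begin{proof}
Extend a strictly psh exhaustion of $\Sigma\setminus C$ by Theorem \ref{known}(1), and apply Lemma \ref{min} with $\Omega=\Omega'=\PP^n$.
\end{proof}

For an arbitrary space curve we shall have only a piece of a suitable surface. The next definition records what is needed of it.

\begin{definition}
A \emph{ridge} along a curve $C\subset\PP^3$ consists of
\begin{enumerate}
\item an open set $\Omega\subseteq\PP^3$ and a closed analytic surface $\Sigma\subset\Omega$ containing $C$;
\item a strictly psh function $\phi$ on $\Omega\setminus\Sigma$ that tends to $+\infty$ along $\Sigma$;
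\item a strictly psh function $\psi$ on $\Sigma\setminus C$ that tends to $+\infty$ along $C$, such that $K=C\cup\{\psi\geq-1\}$ is compact.
\end{enumerate}
We call $K$ the \emph{body} of the ridge, $C\cup\{\psi>1\}$ its \emph{core}, and the compact set $\{-1\leq\psi\leq1\}$ its \emph{rim}.
\end{definition}

A ridge allows one to remove poles that lie in its core.

\begin{proposition}\label{glue}
Let $(\Omega,\Sigma,\phi,\psi)$ be a ridge along $C$, with body $K$ and rim $R$. Let $Z$ be a curve contained in the core. Let $C'$ be a curve or the empty set, with $C'\cap\Sigma\subset C$. Suppose that $w$ is a $2$-positive function on $\PP^3\setminus(C\cup C'\cup Z)$ that is bounded below, tends to $+\infty$ along $C'\setminus C$, and is strictly psh near $R$.

Then $\PP^3\setminus(C\cup C')$ has a $2$-positive exhaustion $\Phi$. Given a compact set $R'$ that misses $K\cup C'$, one can arrange that $\Phi=w$ near $R'$.
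\end{proposition}

\begin{proof}
Using Theorem \ref{known}(1) with $\delta=1/4$, replace $\psi$ by a strictly psh function on a neighborhood of $\Sigma\setminus C$. Then
\[\psi<-\tfrac34\text{ on }\Sigma\setminus K,\qquad\psi>\tfrac34\text{ on }Z\setminus C,\qquad\Sigma\cap\{0\leq\psi\leq\tfrac12\}\subset R.\]
Choose an open set $\Omega'$ with $K\subset\Omega'\Subset\Omega\setminus R'$. Let $V$ and $u$ be given by Lemma \ref{min} with $k=3$. The function $u$ is $2$-positive. It is strictly psh outside $V$, and $u>3/4$ on $Z\setminus C$. We claim that for large $c$:
\begin{enumerate}
\item[(a)] $u<0$ on $\partial\Omega'$;
\item[(b)] at each point where $0\leq u\leq1/4$, at least one of $u$ and $w$ is strictly psh.
\end{enumerate}
For (a), we have $u\leq\psi<0$ on a neighborhood of $\Sigma\cap\partial\Omega'$ in $V$ that does not depend on $c$. On the rest of $\partial\Omega'$ the function $\phi$ is bounded. For (b), suppose that $0\leq u\leq1/4$ at a point where $u$ is not strictly psh. This point lies in $V$, and $|\phi-c-\chi(\psi)|\leq1/8$ there. So it belongs to
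\[V\cap\{0\leq\psi\leq\tfrac12\}\cap\{\phi\geq c\},\]
where we put $\phi=+\infty$ on $\Sigma$. As $c$ grows, these compact sets decrease to a subset of $R$. For large $c$ they lie in the open set where $w$ is strictly psh. This proves the claim.

Choose a smooth function $\tau\colon\PP^3\setminus C\to[0,1]$ that vanishes near $Z\setminus C$ and satisfies $\supp(1-\tau)\subset V\cap\{u>1/2\}$. Then $\tau w$ is smooth and bounded below on $\PP^3\setminus(C\cup C')$. The set $E=V\cap\{u\geq1/4\}$ misses $C'$, and $u$ is proper on it. Apply Remark \ref{convex} to $E$, with $t_0=0$ and $\gamma=\LL(\tau w)$, and put
\[\Phi=\tau w+\theta(u).\]
Here $\theta(u)$ is extended by zero outside $\Omega'$, which gives a smooth function by (a).

By the choice of $\theta$, the function $\Phi$ is $2$-positive at the points of $E$. Near any other point we have $\tau=1$. If the point is outside $\Omega'$, or if $u\leq0$ there, then $\LL\Phi=\LL w$. Otherwise $w$ and $\theta(u)$ are both $2$-positive at the point. One of them is strictly psh there, either by (b) or because the point is outside $V$. So their sum is $2$-positive.

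Finally, $\theta(u)$ tends to $+\infty$ along $C$, and $\tau w$ does so along $C'\setminus C$. Both are bounded below, so $\Phi$ is an exhaustion. It equals $w$ outside $\overline{\Omega'}$, hence near $R'$.
\end{proof}

\section{Reduction to dimension 3}\label{sec:red}

\begin{proposition}\label{reduce}
Let $n\geq4$. If the complement of every connected curve in $\PP^{n-1}$ has a $2$-positive exhaustion, then the same is true in $\PP^n$.
\end{proposition}

\begin{proof}
Let $A\subset\PP^n$ be a connected curve. Its secant variety has dimension at most $3$. Hence the projection $\pi$ from a general point is injective on $A$. Choose coordinates $z=(y,t)$ in which this point is $[0:\dots:0:1]$. Let $\bar A=\pi(A)$, and let $S\subset\PP^n$ be the cone over $\bar A$.

The map $A\to\bar A$ is a homeomorphism. So $A$ is defined in $S$ by an equation $t=s(y)$, where $s$ is a continuous section of $\OO_{\bar A}(1)$ that is holomorphic outside a finite set. The continuous section $t-s(y)$ of $\OO_S(1)$ becomes holomorphic on the normalization of $S$, where the pullback of $\OO_S(1)$ is ample. Thus the normalization of $S\setminus A$ is affine, and $S\setminus A$ is Stein.

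Let $f$ be a $2$-positive exhaustion of $\PP^{n-1}\setminus\bar A$, and let $\bar\omega$ be the Fubini--Study form of $\PP^{n-1}$. By Remark \ref{convex}, we may assume that $\LL f-\bar\omega$ has at least two positive eigenvalues everywhere. Then
\[\phi=f\circ\pi+\log(|z|^2/|y|^2)\]
is an exhaustion of $\PP^n\setminus S$, and $\LL\phi=\pi^*(\LL f-\bar\omega)+\omega$. This form is positive definite on the preimage of any plane on which $\LL f-\bar\omega$ is positive definite. So $\phi$ is $3$-positive, and Corollary \ref{strata} applies.
\end{proof}

\section{Proof of Theorem \ref{affine}}\label{sec:affine}

The following lemma is where connectedness enters. It is essentially contained in Goodman's characterization of affine surfaces \cite{Goo69}.

\begin{lemma}\label{ample}
Let $\Gamma$ be a connected curve on a smooth projective surface $T$. Suppose that $\Gamma$ meets every curve on $T$, and that it contains the support of an effective divisor $D$ with $D^2>0$. Then $T\setminus\Gamma$ is affine.
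\end{lemma}

\begin{proof}
Let $\Gamma_1,\dots,\Gamma_r$ be the components of $\Gamma$, and let $P$ be the positive part of the Zariski decomposition of $D$. It is a nef effective $\mathbb Q$-divisor supported in $\Gamma$, and $P^2\geq D^2>0$. So $P\cdot\Gamma_i>0$ for some $i$.

For such an $i$ and small rational $\epsilon>0$, the divisor $P+\epsilon\Gamma_i$ is again nef. It has positive degree on every component on which $P$ does, and on every component that meets $\Gamma_i$. Repeating this step along a spanning tree of the dual graph of $\Gamma$, we may assume that $P\cdot\Gamma_j>0$ for all $j$.

For small $\epsilon>0$, the divisor $P+\epsilon\sum_j\Gamma_j$ then has support $\Gamma$, positive degree on every curve, and positive square. It is ample by Nakai's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Let $g_1,g_2$ be forms whose common zero set is a curve contained in $B$. Passing to powers, we may assume that they have the same degree $e$. By principalization of ideals, there is a birational morphism $\rho\colon X\to\PP^3$ from a smooth projective threefold with the following properties. It is an isomorphism over $\PP^3\setminus B$, the set $\Delta=\rho^{-1}(B)$ is a simple normal crossings divisor, and $(g_1,g_2)\OO_X=\OO_X(-D)$ for an effective divisor $D$ supported in $\Delta$. The divisor $\Delta$ is connected, because $B$ and the fibers of $\rho$ are connected.

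Let $h$ be the pullback of the hyperplane class, and put $N=eh-D$. We regard $g_1,g_2$ as sections of $N$ without common zeros. Thus $N^2=0$. Since also $h^2\cdot D=0$, we get
\[D^2\cdot N=(eh-N)^2\cdot N=e^2h^2\cdot N=e^3>0.\]
Fix a very ample divisor $G$ on $X$. For some integer $k$, the class $G-kh$ is represented by a divisor supported in $\Delta$. Choose $m$ so large that
\[me>k\qquad\text{and}\qquad D^2\cdot(mN+G)>0.\]
For general $r_1,r_2\in H^0(X,G)$, let
\[T=\{g_1^mr_2-g_2^mr_1=0\},\qquad Q=\{r_1=r_2=0\}.\]
The divisor $T$ is a general member of a base point free subsystem of the ample class $mN+G$. So it is a smooth irreducible surface, not contained in $\Delta$. The set $Q$ is an irreducible curve on $T$, and it meets $\Delta$. We check the hypotheses of Lemma \ref{ample} for $\Gamma=T\cap\Delta$.

First, $(D|_T)^2>0$ by the choice of $m$. Second, the ample divisor $T$ meets each component of $\Delta$ in a connected set. It also meets each curve along which two components intersect. Hence $\Gamma$ is connected.

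Third, the fractions $r_1/g_1^m$ and $r_2/g_2^m$ define a section of $G-mN$ on $T$ whose zero set is $Q$. Suppose that an irreducible curve $C\subset T$ misses $\Delta$. Then $C\neq Q$, so
\[0\leq(G-mN)\cdot C=(k-me)\,h\cdot C<0,\]
which is impossible.

Therefore $T\setminus\Delta$ is affine. Put $\Sigma=\rho(T)$. The fibers of $\rho$ over $B$ have positive dimension, so they meet $T$, and $B\subset\Sigma$. Finally, $\Sigma\setminus B\cong T\setminus\Delta$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We shall build a ridge on the cone over an irreducible curve, with vertex on the curve. The vertex is chosen by the following form of the trisecant lemma.

\begin{lemma}\label{trisecant}
Let $C\subset\PP^3$ be an irreducible curve that lies in no plane. Let $A'$ be a curve not containing $C$, or the empty set. For general $p\in C$, the projection from $p$ maps $C$ birationally onto its image, and the cone over $C$ with vertex $p$ contains no component of $A'$.
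\end{lemma}

\begin{proof}
Let $E$ be $C$ or a component of $A'$. It suffices to show that the line through general points $p\in C$ and $x\in E$ contains no further point $p'$ of $C$. Suppose that it does. Projecting from $x$ and using generic smoothness, we see that the tangent lines of $C$ at $p$ and $p'$ are coplanar. For fixed $p$, the point $p'$ moves with $x$. Hence any two general tangent lines of $C$ meet, so they all lie in one plane or all pass through one point. In characteristic zero, either alternative forces $C$ into a plane.
\end{proof}

\begin{proposition}\label{cone}
Let $C$ and $A'$ be as in Lemma \ref{trisecant}. Let $p\in C$ be general, let $S$ be the cone over $C$ with vertex $p$, and let $H$ be a general plane through $p$. Then there is a ridge $(\Omega,\Sigma,\phi,\psi)$ along $C$ such that $\Sigma\subset S$, $A'\cap\Sigma\subset C$, and the core contains $Z=H\cap S$.
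\end{proposition}

\begin{proof}
Choose coordinates $z=(y_0,y_1,y_2,t)$ with $p=[0:0:0:1]$, and let $\pi$ be the projection from $p$. Let $F(y)$ be a reduced equation of the image $\bar C$ of $C$, so that $S=\{F=0\}$. The point $p$ is a smooth point of $C$ and is not on $A'$. The set $S\cap A'$ is finite.

Let $\Lambda$ be a finite union of rulings of $S$ that contains the singular locus of $S$, the tangent line of $C$ at $p$, and $S\cap A'$. Since $H$ is general, $H\cap\Lambda=\{p\}$. Choose forms $h_j(y)$ of a common degree $m$ whose common zero set is $\Lambda$, and put
\[\kappa=\frac1{2m}\log\frac{\sum_j|h_j(y)|^2}{|z|^{2m}}.\]
This function is smooth outside $\Lambda$, tends to $-\infty$ along $\Lambda$, and satisfies $\LL\kappa\geq-\omega/2$.

\medskip
\noindent\emph{Step 1: local branches.}
Let $a$ be a point of the finite set $C\cap\Lambda$. Write the germ of $S$ at $a$ as $S'_a\cup S''_a$. Here $S'_a$ is the union of the branches of $S$ that contain a branch of $C$, and $S''_a$ is the union of the others. The cone over an irreducible curve is locally irreducible at its vertex, so $S''_p=\emptyset$.

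Choose small disjoint coordinate balls $B_a$ centered at these points. We may assume that in $B_a$ the sets $S'_a$ and $S''_a$ are closed and analytic, with equations $F'_a$ and $F''_a$ whose product is the dehomogenization of $F$. We may also assume that
\begin{gather*}
S'_a\cap S''_a\subset\Lambda,\qquad (C\cup\Lambda)\cap B_a\subset S'_a,\\
C\cap\Lambda\cap B_a=\{a\},\qquad A'\cap S\cap B_a\subset\{a\}.
\end{gather*}
The preimage of $C$ in the normalization of $S'_a$ has no isolated point. By Theorem \ref{known}(2) and (3), the space $S'_a\setminus C$ is Stein. Let $\psi_a$ be a strictly psh exhaustion of it.

\medskip
\noindent\emph{Step 2: a function on the smooth part of the cone.}
Outside $\Lambda$, the curve $C$ is defined in $S$ by an equation $t=s(y)$. Here $s$ is a holomorphic section of $\OO(1)$ over $\bar C\setminus\pi(\Lambda)$. On the manifold $S\setminus(C\cup\Lambda)$ put
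\[\psi_0=\log\frac{|z|^2}{|t-s(y)|^2}+\kappa.\]
Then $\LL\psi_0\geq\omega/2$, and $\psi_0$ tends to $+\infty$ along $C\setminus\Lambda$. We claim that
\begin{equation}\label{pinch}
\psi_0\to-\infty\quad\text{at each point of $\Lambda\setminus C$, and at each $a\in C\cap\Lambda$ along $S''_a$.}
\end{equation}
Indeed, let $z_i\in S\setminus(C\cup\Lambda)$ converge to a point $z\neq p$, and let $c_i$ be the point of $C\setminus\{p\}$ on the ruling through $z_i$. If the $c_i$ stay away from $z$, then the first term of $\psi_0(z_i)$ is bounded above. In both cases of \eqref{pinch} they do stay away from $z$, while $\kappa(z_i)\to-\infty$.

\medskip
\noindent\emph{Step 3: construction of $\psi$.}
Choose concentric balls $B'_a\Subset B_a$, and smooth functions $\tau_a\geq0$ with compact support in $B'_a$ that equal $1$ near $a$. The compact set $\Lambda\cap\supp d\tau_a$ misses $C$. Subtracting a constant from $\psi_a$, we may assume that $\psi_a<0$ on this set.

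Let $\theta_0$ be smooth and convex, zero on $(-\infty,0]$, with $\theta_0'>0$ on $(0,\infty)$. Put $\beta_a=\tau_a\theta_0(\psi_a)$ on $S'_a\setminus C$, and $\beta_a=0$ on the rest of $S\setminus C$. Let
\[E_a=\{z\in S'_a\setminus C: z\in\supp d\tau_a,\ \psi_a(z)\geq0\}.\]
On $S'_a\setminus(C\cup E_a)$ the function $\beta_a$ is psh, and it is strictly psh where it is positive. The closure of $E_a$ misses $\Lambda$, so $\psi_0$ is proper and bounded below on $E_a$.

Since $S'_p$ is all of $S$ near $p$, we have $\beta_p>0$ on $Z\setminus C$ near $p$. On the rest of $Z\setminus C$ the function $\psi_0$ is bounded below, because $Z\cap\Lambda=\{p\}$. Choose $t_0$ smaller than this bound and than the infimum of $\psi_0$ on $\bigcup E_a$. By Remark \ref{convex}, there is a function $\theta$ as in that remark such that
\[\beta=\theta(\psi_0)+\sum_a\beta_a\]
is strictly psh at the points of $\bigcup E_a$. We extend $\theta(\psi_0)$ by zero on $\Lambda\setminus C$. By \eqref{pinch}, it then vanishes in a neighborhood of $\Lambda\setminus C$.

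Put $\Sigma^\circ=C\cup\{\beta>0\}$. It contains $Z$. Near each of its points outside $\Lambda$, it coincides with $S$. Each point of $\Sigma^\circ\cap\Lambda$ lies in some $B'_a$, and by \eqref{pinch} the set $\Sigma^\circ$ coincides with $S'_a$ near that point. Thus $\Sigma^\circ$ is a locally closed analytic surface, and $A'\cap\Sigma^\circ\subset C$.

On $\Sigma^\circ\setminus C$ the function $\beta$ is strictly psh. It tends to $+\infty$ along $C$: use $\psi_0$ at the points of $C\setminus\Lambda$, and $\psi_a$ at the point $a$. On $S\setminus C$ it is upper semicontinuous, so $C\cup\{\beta\geq\epsilon\}$ is compact for every $\epsilon>0$. Choose $\epsilon>0$ with $\beta\geq4\epsilon$ on $Z\setminus C$, and put $\psi=\beta/\epsilon-2$ on $\Sigma^\circ\setminus C$. Then $K=C\cup\{\psi\geq-1\}$ is compact, and $\psi\geq2$ on $Z\setminus C$.

\medskip
\noindent\emph{Step 4: construction of $\phi$.}
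On $\PP^3\setminus S$ put
\[\phi_0=\log\frac{|z|^2\sum_i|\partial F/\partial y_i|^2}{|F|^2}+\kappa.\]
The fraction is homogeneous of degree zero, and $\LL\phi_0\geq\omega/2$. The partial derivatives of $F$ have no common zero outside $\Lambda$. Hence $e^{-\phi_0}$ extends smoothly to $\PP^3\setminus\Lambda$, with zero set $S\setminus\Lambda$.

On $B_a\setminus S'_a$, with coordinates $\zeta$, put
\[\phi_a=-\log|F'_a|^2+|\zeta|^2-c_a,\]
where $c_a$ is a constant. The difference $q_a=\phi_0-\phi_a$ extends smoothly to $B_a\setminus(\Lambda\cup S''_a)$, and this set contains $S'_a\setminus\Lambda$. On $S'_a$ we have $dF=F''_a\,dF'_a$. Together with Euler's relation, this shows that $q_a-\kappa$ is bounded above on $(S'_a\cap\overline{B'_a})\setminus\Lambda$. Hence $q_a\to-\infty$ as one approaches $\Lambda$ within $S'_a\cap\overline{B'_a}$. On the other hand, the compact set $K\cap S'_a\cap\partial B'_a$ misses $\Lambda$. We choose $c_a$ so large that $q_a>1$ on it.

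Now assign a germ $\phi$ to each point $z\in K$:
\[\phi=\begin{cases}
\phi_a&\text{if }z\in\Lambda\cap B'_a,\\
\phi_a+\mu(q_a)&\text{if }z\in(S'_a\cap\overline{B'_a})\setminus\Lambda,\\
\phi_0&\text{otherwise.}
\end{cases}\]
Near a point of the first kind, $K$ lies in $S'_a$, and $q_a<-1$ at the points of the second kind. There the second germ equals $\phi_a$. At a point of the second kind on $\partial B'_a$, the second germ equals $\phi_0$. It follows that the smooth germs $e^{-\phi}$ form a section over $K$ of the sheaf of smooth functions. This section extends to a smooth function on a neighborhood $\Omega$ of $K$.

At every point of $K$, the zero set of $e^{-\phi}$ is the germ of $\Sigma^\circ$. Outside this zero set, $\phi$ is strictly psh, the second formula being a regularized maximum of $\phi_a$ and $\phi_0$. After shrinking $\Omega$, these statements hold throughout $\Omega$. Put $\Sigma=\Sigma^\circ\cap\Omega$. Then $(\Omega,\Sigma,\phi,\psi)$ is the required ridge.
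\end{proof}

For a form $g$ of degree $d$ on $\PP^3$, put $\phi_g=\log(|z|^{2d}/|g|^2)$. This is a strictly psh exhaustion of the complement of $\{g=0\}$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\PP^n\setminus A$ has a $2$-positive exhaustion. We may perturb it to a Morse function, and its critical points then have index at most $2n-2$. By duality,
\[\widetilde H^0(A;\ZZ)\cong H^1(\PP^n,A;\ZZ)\cong H_{2n-1}(\PP^n\setminus A;\ZZ)=0.\]
So $A$ is connected.

Conversely, let $A$ be connected. For $n=2$ its complement is Stein. By Proposition \ref{reduce}, we may therefore assume that $n=3$. Let $C$ be an irreducible component of $A$, and let $A'$ be the union of the other components. If $C$ lies in a plane, then it is a complete intersection, and we conclude by Theorem \ref{affine} and Corollary \ref{strata}.

Assume that $C$ lies in no plane. Take $S$, $H=\{\lambda=0\}$, $Z=H\cap S$ and the ridge along $C$ from Proposition \ref{cone}. Let $R_1$ be its rim. Then $R_1\subset S$, and $R_1$ misses $A\cup Z$. In particular, it misses $H$. We shall construct a $2$-positive exhaustion of $\PP^3\setminus(A\cup Z)$ that is strictly psh near $R_1$.

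The curve $B=A\cup Z$ is connected and contains the complete intersection $Z$. By Theorem \ref{affine}, it lies on an irreducible surface $\Sigma_2=\{g=0\}$ such that $Y=\Sigma_2\setminus B$ is smooth and affine. Since $C$ is not planar, $\Sigma_2\neq H$. The closed subsets $S\cap Y$ and $H\cap Y$ of $Y$ are disjoint, because $S\cap H=Z\subset B$. So there is a regular function $f$ on $Y$ that equals $0$ on $S\cap Y$ and $1$ on $H\cap Y$.

Let $\sigma\geq0$ be a strictly psh exhaustion of $Y$. Choose $b\geq0$ with $\sigma<b-1$ on the compact set $R_1\cap\Sigma_2$, and put
\[\psi_2=\sigma-b+(b+2)|f|^2.\]
Then $(\PP^3,\Sigma_2,\phi_g,\psi_2)$ is a ridge along $B$. Its body misses $R_1$. Its core contains the curve $Z_2=H\cap\Sigma_2$, so its rim $R_2$ misses $H$.

The function $w_0=M(\phi_\lambda,\phi_g+c)$ is $2$-positive and bounded below on $\PP^3\setminus Z_2$. The compact set $R_1\cup R_2$ misses $H$. For large $c$ we therefore have $w_0=\phi_\lambda$ near this set, and $w_0$ is strictly psh there. Apply Proposition \ref{glue} to the ridge along $B$, with the curve $Z_2$, with $C'=\emptyset$, $w=w_0$ and $R'=R_1$. We obtain a $2$-positive exhaustion $w_1$ of $\PP^3\setminus(A\cup Z)$ that equals $w_0$ near $R_1$.

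Finally, apply Proposition \ref{glue} to the ridge along $C$, with the curve $Z$, with $C'=A'$ and $w=w_1$. The result is a $2$-positive exhaustion of $\PP^3\setminus A$.
\end{proof}

\section{Remarks and questions}\label{sec:q}

\subsection{Sharpness and consequences}
For $n\geq3$, the number $n-1$ in Theorem \ref{main} cannot be lowered. A general linear subspace of dimension $n-2$ misses $A$, and by the maximum principle an $(n-2)$-complete manifold contains no compact submanifold of that dimension.

Combining Theorem \ref{main} with \cite{AG62}, we recover the case of curves in Col\c toiu's theorem, as one of several equivalent statements.

\begin{corollary}
For a curve $A\subset\PP^n$, with $n\geq2$, the following are equivalent.
\begin{enumerate}
\item $A$ is connected.
\item $\PP^n\setminus A$ is $(n-1)$-complete.
\item $H^i(\PP^n\setminus A,\mathcal F)=0$ for all $i\geq n-1$ and all coherent analytic sheaves $\mathcal F$ on $\PP^n\setminus A$.
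\item The same vanishing holds for Zariski cohomology and all coherent algebraic sheaves.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main} gives (1)$\Leftrightarrow$(2), and (1)$\Leftrightarrow$(4) is Hartshorne's theorem. The implication (2)$\Rightarrow$(3) is \cite{AG62}. If (3) holds, the Hodge--de Rham spectral sequence gives $H^{2n-1}(\PP^n\setminus A;\mathbb C)=0$. Then (1) follows by duality, as in the proof of Theorem \ref{main}.
\end{proof}

In particular, failure of $(n-1)$-completeness can never be used to show that a connected curve is not a set-theoretic complete intersection. Our argument does not produce equations for the curve.

\subsection{Some open questions}
Hartshorne's theorem holds for sets of any positive dimension, whereas our proof treats only curves.

\begin{question}
Let $A\subset\PP^n$ be a connected algebraic set of dimension at least two. Is $\PP^n\setminus A$ always $(n-1)$-complete?
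\end{question}

Under the hypothesis of Theorem \ref{affine}, the manifold $\PP^3\setminus B$ is the union of two Stein open sets. One is $\PP^3\setminus\Sigma$, and the other is a Stein neighborhood of $\Sigma\setminus B$, which exists by \cite{Siu76}. The gluing in \S\ref{sec:main} does not give such a covering for an arbitrary connected curve.

\begin{question}
Is the complement of every connected curve in $\PP^3$ the union of two Stein open sets?
\end{question}

\end{document}
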